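# The optimal rate for the log-barrier is $T^{-3/2}$: acceleration under relative smoothness for power and polynomial kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mirror descent minimizes a convex function that is $L$-smooth relative to a kernel $h$ at the rate $LD_h(x^*,x^0)/T$. This rate is essentially optimal for the entropy. Whether it can be improved for the log-barrier (Burg entropy) has been open. We show that it can, and that the optimal dimension-free rate is $\Theta(LD_h(x^*,x^0)/T^{3/2})$. For relatively strongly convex problems, the optimal dependence on the condition number is $\kappa^{2/3}$. More generally, we find the optimal exponent for every separable power kernel. The entropy is the only one whose exponent is 1. We also prove the rate $O(T^{-2})$ for every convex polynomial kernel.

## 1. Introduction

Write $D_h(u,x)=h(u)-h(x)-\langle\nabla h(x),u-x\rangle$. A convex function $f$ is *$L$-smooth relative to $h$* if $Lh-f$ is convex. It is *$\mu$-strongly convex relative to $h$* if $f-\mu h$ is convex. Put $\kappa=L/\mu$.

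### Previous results

Mirror descent has error at most $LD_h(x^*,x^0)/T$ after $T$ steps, and needs $O(\kappa\log(1/\varepsilon))$ steps when $\mu>0$ [4, 5, 13]. Whether it can be accelerated was asked in [4, 7, 13]. The following is known.

* Dragomir, Taylor, d'Aspremont and Bolte [9] proved an $\Omega(1/T)$ lower bound for Bregman methods when the kernel is chosen adversarially.
* Aguirre and Ostrovskii [1] proved that, for the entropy on the simplex, mirror descent is optimal among deterministic methods up to a logarithm. They name the log-barrier on the orthant as the most notable open case.
* Hanzely, Richtárik and Xiao [11] obtain $O(T^{-\gamma})$ when $h$ has triangle scaling exponent $\gamma$. This gives no acceleration for the log-barrier or for $\sum_i x_i^p$ with $p>2$.
* Chen, Luo, Wei, Xu and Yao [6] obtain accelerated rates under a generalized Cauchy–Schwarz inequality. For the log-barrier that inequality already fails for $f=h$ and $\mu=0$, because $D_h$ is scale invariant.
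* The adaptive methods of [11, 16, 18] have accelerated bounds whose constants depend on the trajectory or on a sublevel set, not only on $L$ and $D_h(x^*,x^0)$.

To my knowledge, the best uniform guarantees for the log-barrier have therefore remained $O(1/T)$ and $O(\kappa\log(1/\varepsilon))$.

### Results

For $s\in\mathbb R$ let $h_s(x)=\sum_{i=1}^n\varphi(x_i)$, where $\varphi''(t)=t^{-s}$. Explicitly, $\varphi(t)=t\log t$ for $s=1$, $\varphi(t)=-\log t$ for $s=2$, and $\varphi(t)=t^{2-s}/((1-s)(2-s))$ otherwise. The domain is $X=(0,\infty)^n$ for $s\ge1$ and $X=[0,\infty)^n$ for $s<1$. Objectives are convex and $C^1$ on $X$. A query at $x\in X$ returns $f(x)$ and $\nabla f(x)$.

The optimal dimension-free rate is
$$\rho_s(T)=\sup_{n,\;x^0\in X,\;D_0>0}\ \inf_{\mathcal A}\ \sup_f\ \frac{\mathbb E f(\hat x)-\min f}{D_0}.$$
Here $\mathcal A$ ranges over randomized algorithms that make $T$ queries and output $\hat x$. The function $f$ is 1-smooth relative to $h_s$ and has a minimizer with $D_{h_s}(x^*,x^0)\le D_0$. Define
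$$\gamma(s)=\begin{cases}2,& s\le0,\\ 2-s,&0\le s\le1,\\ 2-1/s,& s\ge1.\end{cases}$$

**Theorem 1.** *For every $s\neq1$ there are $c_s,C_s>0$ such that, for all $T\ge1$,*
$$c_sT^{-\gamma(s)}\le\rho_s(T)\le C_sT^{-\gamma(s)}.$$
*In particular, the optimal rate for the log-barrier is $\Theta(T^{-3/2})$. For the entropy, $c/(T\log 2T)\le\rho_1(T)\le1/T$.*

The upper bounds also hold for constrained and composite problems.

**Theorem 2.** *Let either $h=h_s$ with $s\ne1$ and $\gamma=\gamma(s)$, or let $h$ be a convex polynomial on $X=\mathbb R^n$ and $\gamma=2$. Let $F=f+\Psi$, where $f$ is convex and $L$-smooth relative to $h$ on $X$. Assume that $\Psi$ is a known proper closed convex function whose domain is bounded, lies in $\overline X$, and meets $X$. Fix $x^0\in X$. There are deterministic methods with the following guarantees for all $u\in X$.*

*(a) After $T\ge1$ queries, $F(\hat x)-F(u)\le CL\,D_h(u,x^0)/T^{\gamma}$.*

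*(b) If $f-\mu h$ is convex, $0<\mu\le L$ and $0<\varepsilon\le1$, then $F(\hat x)-F(u)\le\varepsilon LD_h(u,x^0)$ after $C\kappa^{1/\gamma}\log(2/\varepsilon)$ queries.*

*The constant $C$ depends only on $s$, or only on the degree of the polynomial.*

The bounds do not depend on the size of $\operatorname{dom}\Psi$. Taking $\Psi$ to be the indicator of a box containing $\{u:D_h(u,x^0)\le D_0\}$ gives the upper bounds of Theorem 1 for $s\neq1$. Mirror descent gives the one for $s=1$. For $s>1$ the method makes one query at a point $\bar x$ that dominates $\operatorname{dom}\Psi$ coordinatewise, and this point may be infeasible.

The lower bounds of Theorem 1 follow from the next theorem. An oracle is *local* if its answer at $x$ depends only on the restriction of $f$ to an arbitrarily small neighborhood of $x$.

**Theorem 3.** *Let $s\ne1$ and $T\ge1$. There are $n=O(T^3)$, $x^0$, $D_0>0$ and a distribution of convex functions, each 1-smooth relative to $h_s$ and having a minimizer with $D_{h_s}(x^*,x^0)\le D_0$, with the following property. Every randomized algorithm making $T$ queries to a local oracle has error at least $c_sD_0T^{-\gamma(s)}$ with probability at least $1/2$. For $s=1$ the same holds with error $cD_0/(T\log2T)$.*

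*For $s\ne1$ there is also a distribution with $\kappa\le C_sT^{\gamma(s)}$ on which, with probability at least $1/2$, the error remains at least one sixth of the initial error. Thus the exponent of $\kappa$ in Theorem 2(b) is optimal for $h_s$.*

The Euclidean case $s=0$ is classical [14, 15]. Theorem 2(a) for $0<s<1$ also follows from [11]. The lower bound for $s=1$ is a randomized, unconstrained version of [1]. The main new results are the upper bounds for $s>1$, for $s<0$ and for general polynomial kernels, and the matching lower bounds for $s>0$, $s\neq1$.

**Two examples.** The Poisson objective $\sum_j[(Ax)_j-b_j\log(Ax)_j]$, with $A,b\ge0$, is $\|b\|_1$-smooth relative to the log-barrier [4]. Theorem 2 gives the rate $T^{-3/2}$ for it, with any convex regularizer.

The D-optimal design objective $-\log\det\sum_i x_iv_iv_i^\top$ is 1-smooth relative to the log-barrier [13]. On the simplex take $x^0=\mathbf 1/n$ and $u=(1-T^{-2})x^*+T^{-2}x^0$, with $T\ge2$. Then $D_h(u,x^0)\le2n\log T$ and $f(u)-f(x^*)\le2n/T^2$. The error is $O(n\log T/T^{3/2})$, compared with $O(n\log T/T)$ for mirror descent.

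### Main idea and credits

Consider the log-barrier, started at $\mathbf 1$. During an epoch of $O(N)$ averaging steps the iterates stay above a constant, so Euclidean acceleration is available. It costs $(u_i-1)^2/N^2$ in coordinate $i$. This is $O(D_\varphi(u_i,1)/N^{3/2})$ only when $u_i\lesssim\sqrt N$.

For larger coordinates we use the fact that $f-Lh$ is concave and coordinatewise nondecreasing. This turns two gradients into a *convex, nonlinear lower model* of $f$. The model's surplus pays for the errors on large coordinates.

We also use estimate sequences [15], acceleration by optimistic averaging [12], Bregman cocoercivity [8] and decreasing regularization [2]. The surplus plays the role of the correction terms used in online learning [17]. The lower bound builds on the shifted-coordinate constructions of [10, 14] and, like [1], smooths by partial minimization.

Throughout, vector inequalities are coordinatewise. Constants $c,C>0$ depend only on $s$ or on the degree. We scale so that $L=1$. We count queries, and assume that auxiliary convex problems involving only known functions are solved exactly.

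## 2. Reduction to one epoch

We use the following standard fact. If $R$ is convex and differentiable, $P-R$ is convex, and $z$ minimizes $P$, then
$$P(u)\ge P(z)+D_R(u,z)\quad\text{for all }u.\tag{1}$$

A *state* is a pair $(x,a)$ with $x\in X\cap\operatorname{dom}\Psi$ and $a\in X$. When $s>1$ we also require $a\le8x$.

**Proposition 4.** *In the setting of Theorem 2, let $0<\mu\le1$ and $G=f+\Psi+\mu r$, where $r-h$ is affine. With at most $C\mu^{-1/\gamma}$ queries one can map any state $(x,a)$ to a state $(x^+,a^+)$ such that, for all $u\in X\cap\operatorname{dom}\Psi$,*
$$G(x^+)-G(u)+\nu\mu D_h(u,a^+)\le\vartheta\,\big[G(x)-G(u)+\nu\mu D_h(u,a)\big].\tag{2}$$
*Here $(\vartheta,\nu)=(\frac18,\frac78)$ if $s>1$, and $(\vartheta,\nu)=(\frac14,0)$ in the other cases.*

Sections 3 and 4 prove this proposition.

*Proof of Theorem 2.* We may assume $u\in\operatorname{dom}\Psi$. Put $D_0=D_h(u,x^0)$. Let $w^0$ minimize $\langle\nabla f(x^0),\cdot\rangle+\Psi+2D_h(\cdot,x^0)$. A minimizer exists because $\operatorname{dom}\Psi$ is bounded. For $s>1$ it lies in $X$ because $\varphi'(0+)=-\infty$. Relative smoothness, convexity and (1) give
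$$F(w^0)-F(u)+D_h(w^0,x^0)+2D_h(u,w^0)\le2D_0.\tag{3}$$
Start from the state $(w^0,a^0)$ with $a^0=w^0$.

(a) Let $\mu_k=2^{-k}$ and $r=D_h(\cdot,x^0)$. Obtain $(w^k,a^k)$ from $(w^{k-1},a^{k-1})$ by Proposition 4 with $\mu=\mu_k$. Set
$$E_k=F(w^k)-F(u)+\mu_kD_h(w^k,x^0)+\nu\mu_kD_h(u,a^k).$$
By (3), $E_0\le2D_0$. By (2) and $\mu_k\le\mu_{k-1}$,
$$E_k\le\vartheta E_{k-1}+(1-\vartheta)\mu_kD_0.$$
Since $\vartheta\le1/4$, induction gives $F(w^k)-F(u)\le E_k\le2\mu_kD_0$. Computing $w^k$ takes $O(2^{k/\gamma})$ queries. Output the last $w^k$ that fits in the budget.

(b) Apply Proposition 4 repeatedly, with $f-\mu h$ in place of $f$ and with $r=h$, so that $G=F$. By (2) and (3), the error after $k$ epochs is at most $2\cdot4^{-k}D_0$. ∎

## 3. The log-barrier and all kernels with $s>1$

Put
$$\pi(t)=-\varphi'(t)=\frac{t^{1-s}}{s-1},\qquad \eta=\min\Big\{\frac{s-1}4,\;2^{-s-1}\Big\}.$$
Write $\operatorname{lin}_y(v)=f(y)+\langle\nabla f(y),v-y\rangle$. For $x,y,v\in X$,
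$$\operatorname{lin}_y(v)\le f(v)\le\operatorname{lin}_x(v)+D_h(v,x).\tag{4}$$
Fix the other coordinates of $v$, divide by $v_i$, and let $v_i\to\infty$. This gives
$$\partial_if(y)-\partial_if(x)\le\pi(x_i).\tag{5}$$

Choose $\bar x\in X$ with $\operatorname{dom}\Psi\subset Z:=\{z:0\le z\le\bar x\}$. Query $\bar x$ and move the linear function $\langle\nabla f(\bar x),\cdot\rangle$ from $f$ to $\Psi$. We may thus assume $\nabla f(\bar x)=0$. Then (5) gives
$$-\pi(x_i)\le\partial_if(x)\le\pi(\bar x_i)\qquad(x\in X).\tag{6}$$
In particular, $f-h$ is concave and coordinatewise nondecreasing.

### 3.1 Lower models

For $y,y'\in X$ define
$$K_{y,y'}(u)=h(u)+\max\Big\{\tfrac12(\operatorname{lin}_y-h)(v)+\tfrac12(\operatorname{lin}_{y'}-h)(v'):\ v,v'\in X,\ v+v'\le2u\Big\},$$
and let $\ell_y=K_{y,y}$. By concavity, $\ell_y(u)=h(u)+\max_{v\le u}(\operatorname{lin}_y-h)(v)$. These functions are separable, and they are determined by the oracle answers at $y$ and $y'$.

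**Lemma 5.** *The function $K_{y,y'}$ is convex and $C^1$ on $X$, extends continuously to $\overline X$, and satisfies $K_{y,y'}\le f$ on $X$. Moreover,*
$$\ell_y\ge\operatorname{lin}_y,\qquad\partial_i\ell_y(u)=\max\{\partial_if(y),-\pi(u_i)\}.\tag{7}$$
*With $d_i(u_i)=\partial_i\ell_y(u)-\partial_i\ell_{y'}(u)$, we have*
$$K_{y,y'}(u)-\tfrac12\big(\ell_y(u)+\ell_{y'}(u)\big)\ge\frac\eta4\sum_iu_i^s\,d_i(u_i)^2\qquad(u\in Z).\tag{8}$$

*Proof.* For feasible $v,v'$, the expression being maximized is at most
$$\tfrac12(f-h)(v)+\tfrac12(f-h)(v')\le(f-h)\big(\tfrac{v+v'}2\big)\le(f-h)(u).$$
Hence $K_{y,y'}\le f$. The choice $v=v'=u$ gives $\ell_y\ge\operatorname{lin}_y$.

Now work in one coordinate, with slopes $g=\partial_if(y)$ and $g'=\partial_if(y')$. Write $K=\varphi+m$, where $m(u)$ is the maximum. For $\sigma>\max\{g,g',0\}$ define $v,v'$ by
$$\pi(v)=\sigma-g,\qquad\pi(v')=\sigma-g'.$$
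As $\sigma$ increases, $u=(v+v')/2$ decreases from some $u^*\in(0,\infty]$ to $0$. These are the Lagrange conditions for the maximum, so $(v,v')$ is optimal and $m'(u)=\sigma$. Since $dv/d\sigma=-v^s$, and likewise for $v'$,
$$K''(u)=\frac1{u^s}-\frac2{v^s+(v')^s}\ge0\qquad(u<u^*),$$
by convexity of $t\mapsto t^s$.

If $u^*<\infty$, then $g,g'<0$, we have $\sigma\to0$ as $u\to u^*$, and $m$ is constant on $[u^*,\infty)$. So in all cases $K$ is $C^1$ and convex. For $u<u^*$, the derivative $K'(u)=\sigma-\pi(u)$ lies between $g$ and $g'$, because $u$ lies between $v$ and $v'$. Hence $K$ extends continuously to $0$. Taking $g=g'$ gives the derivative formula in (7).

For (8), let $\ell$ and $\tilde\ell$ be the scalar models with slopes $g$ and $g'$, and let $|e|\le u/2$. The maximizers defining $\ell(u+e)$ and $\tilde\ell(u-e)$ form a feasible pair for $K(u)$. Therefore
$$\begin{aligned}2K(u)&\ge\ell(u+e)+\tilde\ell(u-e)-[\varphi(u+e)+\varphi(u-e)-2\varphi(u)]\\&\ge\ell(u)+\tilde\ell(u)+e\,d(u)-2^su^{-s}e^2.\end{aligned}$$
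For $0<u\le\bar x_i$, (6) and (7) give $|d(u)|\le2\pi(u)$. Thus $e=\eta u^sd(u)$ satisfies $|e|\le u/2$, and substituting it proves (8). The case $u=0$ follows by continuity. ∎

### 3.2 The surplus controls the change of model

**Lemma 6.** *For every $\epsilon>0$ there is $\Lambda=\Lambda(s,\epsilon)$ with the following property. Let $a,b,y,y'\in X$ with $a\le b$, and put*
$$R(z)=h(z+b),\qquad\Delta=\ell_y-\ell_{y'},\qquad\delta=\nabla f(y)-\nabla f(y').$$
*Let $S$ be either $K_{y,y'}-\frac12(\ell_y+\ell_{y'})$ or $D_R(\cdot,a)$. Then for all $u,z\in Z$,*
$$|\Delta(u)-\Delta(z)|\le\Lambda D_R(u,z)+S(u)+\epsilon\sum_ib_i^s\delta_i^2.$$

*Proof.* By separability we may work in one coordinate. By (6) and (7), $d=\Delta'$ is locally Lipschitz on $(0,\bar x_i]$ and satisfies there
$$|d(v)|\le|\delta|,\qquad|d(v)|\le2\pi(v),\qquad|d'(v)|\le v^{-s}\ \text{ a.e.}$$
Put $p=\min(u,z)+b$, $q=\max(u,z)+b$ and $D=D_\varphi(u+b,z+b)$. Since $\varphi''$ is decreasing,
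$$D\ge D_\varphi(p,q)=\int_p^q(\pi(v)-\pi(q))\,dv\ge\tfrac12(q-p)^2q^{-s}.\tag{9}$$
If $q\ge2p$, then $\pi(q)\le(3/4)^{s-1}\pi(v)$ on the left half of $[p,q]$. That half carries at least half of $\int_p^q\pi$. Hence
$$q\ge2p\quad\Longrightarrow\quad D\ge c\int_p^q\pi(v)\,dv.\tag{10}$$

We claim that, for every $\epsilon>0$,
$$\Big|\int_z^ud(v)\,dv\Big|\le C_\epsilon D+\epsilon\,\big(u^sd(u)^2+b^s\delta^2\big).\tag{11}$$

*Case 1: $q\ge2p$.* For $v\le b$ we have $|d(v)|\le\epsilon b^{s-1}\delta^2+b^{1-s}/(4\epsilon)$. For $v>b$ we have $|d(v)|\le2^s\pi(v+b)$. Thus
$$|d(v)|\le\epsilon b^{s-1}\delta^2\,\mathbf 1_{v\le b}+C_\epsilon\pi(v+b).$$
Integrate and use (10).

*Case 2: $q<2p$ and $p\le2b$.* Then $q\le4b$. The integral is at most
$$|\delta|(q-p)\le\epsilon b^s\delta^2+\frac{(q-p)^2}{4\epsilon b^s},$$
and (9) applies.

*Case 3: $q<2p$ and $p>2b$.* Then $\min(u,z)>q/4$. By the bound on $d'$, the integral is at most
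$$(q-p)|d(u)|+\frac{(q-p)^2}{(q/4)^s}\le\epsilon u^sd(u)^2+\Big(1+\frac1{4\epsilon}\Big)\frac{(q-p)^2}{(q/4)^s},$$
and (9) applies again. This proves (11).

Since $\epsilon$ in (11) is arbitrary, it remains to show that $u^sd(u)^2\le C(S(u)+b^s\delta^2)$. For the first choice of $S$ this is (8).

For the second choice it is immediate if $u\le3b$. If $u>3b$, then $u+b\ge2(a+b)$. Inequality (10), applied to the pair $u,a$, gives
$$S(u)\ge c\,\frac{u+b}2\,\pi(u+b)\ge c'u^{2-s}.$$
On the other hand, $u^sd(u)^2\le4u^s\pi(u)^2=Cu^{2-s}$. ∎

**Lemma 7.** *Let $a\in X$, $N\ge1$, $b=N^{1/s}a$ and $R=h(\cdot+b)$. Put $\epsilon_0=64^{-s}\eta/2$.*

*(i) If $x,y\ge a/64$ and $\delta=\nabla f(y)-\nabla f(x)$, then $\epsilon_0\sum_ib_i^s\delta_i^2\le ND_f(x,y)$.*

*(ii) For all $u\in X$, $D_R(u,a)\le CN^{1-\gamma}D_h(u,a)$.*

*Proof.* (i) Put $\underline a=a/64$ and $e_i=\eta\,\underline a_i^s\delta_i$. By (5), $|\delta_i|\le\pi(\underline a_i)$, so $|e_i|\le\underline a_i/2$. Inequality (4) with $v=x+e$ gives
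$$D_f(x,y)\ge\langle\delta,e\rangle-D_h(x+e,x)\ge(\eta-2^{s-1}\eta^2)\sum_i\underline a_i^s\delta_i^2\ge\epsilon_0\sum_ia_i^s\delta_i^2.$$

(ii) By separability and homogeneity, take $n=1$ and $a=1$. Then $b\ge1$ and $b^{1-s}=N^{1-\gamma}$. On $(0,2]$ we have $\varphi''(v+b)\le2^sb^{-s}\varphi''(v)$, which settles $u\le2$. For $u>2$ we have $D_R(u,1)\le(u-1)\pi(b)$, because $\varphi$ is decreasing. By convexity, $D_\varphi(u,1)\ge(u-1)D_\varphi(2,1)$. ∎

### 3.3 The algorithm

The input is a state $(x,a)$ and an integer $N\ge1$. Take $b$ and $R$ from Lemma 7, and $\Lambda=\Lambda(s,\epsilon_0)$ from Lemma 6. Set
$$x_0=x,\qquad A_t=N+t,\qquad Q_0=\Lambda D_R(\cdot,a).$$
Write $\ell_t=\ell_{x_t}$ and $K_t=K_{x_t,x_{t-1}}$. Query $x_0$. For $t=1,\dots,7N$:

1. Let $H_t(z)=A_t\,r\big((A_{t-1}x_{t-1}+z)/A_t\big)-A_{t-1}r(x_{t-1})$, and compute
$$z_t=\arg\min_{z\in Z}\{Q_{t-1}(z)+\ell_{t-1}(z)+\Psi(z)+\mu H_t(z)\}.$$
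2. Query $x_t=(A_{t-1}x_{t-1}+z_t)/A_t$.
3. Let $\bar H_t$ be the tangent affine function of $H_t$ at $z_t$. Let $S_1=D_R(\cdot,a)$, and $S_t=K_t-\frac12(\ell_t+\ell_{t-1})$ for $t\ge2$. Set
$$Q_t=Q_{t-1}+\ell_t+S_t+\Psi+\mu\bar H_t.$$

Output $x^+=x_{7N}$ and the point $a^+$ defined by $\nabla h(a^+)=\frac1{7N}\sum_{t=1}^{7N}\nabla h(x_t)$.

*Proof of Proposition 4 for $s>1$.*

**The steps are well defined.** For $t\ge1$,
$$Q_t=(\Lambda+1)D_R(\cdot,a)+\tfrac12\ell_1+\sum_{j=2}^tK_j+\tfrac12\ell_t+t\Psi+\mu\sum_{j=1}^t\bar H_j.\tag{12}$$
By Lemma 5, $Q_t-\Lambda R$ is convex for all $t\ge0$. Step 1 minimizes a closed, strictly convex function with bounded domain, so $z_t$ exists. Also $x_t\in X\cap\operatorname{dom}\Psi$.

The vector $A_tx_t$ is nondecreasing in $t$. Hence $x_t\ge x_0/8\ge a/64$ and $x_t\le8x^+$. Each coordinate of $a^+$ is a mean of the corresponding coordinates of the $x_t$. So $a^+\le8x^+$, and the output is a state.

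**An identity.** For any differentiable $\phi$, the relation $A_{t-1}(x_t-x_{t-1})=z_t-x_t$ gives
$$A_t\phi(x_t)-A_{t-1}\phi(x_{t-1})=\phi(x_t)+\langle\nabla\phi(x_t),z_t-x_t\rangle-A_{t-1}D_\phi(x_{t-1},x_t).\tag{13}$$

**Lower bound on $Q_t$.** Let $P_t=Q_{t-1}+\ell_{t-1}+\Psi+\mu\bar H_t$. Replacing $H_t$ by its tangent preserves the optimality condition at $z_t$, so $z_t$ minimizes $P_t$. With $\Delta_t=\ell_t-\ell_{t-1}$ we have $Q_t=P_t+\Delta_t+S_t$. For $u\in Z$, apply (1), then Lemma 6 and Lemma 7(i):
$$\begin{aligned}Q_t(u)&\ge P_t(z_t)+\Lambda D_R(u,z_t)+\Delta_t(u)+S_t(u)\\&\ge P_t(z_t)+\Delta_t(z_t)-A_{t-1}D_f(x_{t-1},x_t)\\&=Q_{t-1}(z_t)+\big[\ell_t(z_t)-A_{t-1}D_f(x_{t-1},x_t)\big]+\Psi(z_t)+\mu H_t(z_t).\end{aligned}$$
By (7) and (13), the bracket is at least $A_tf(x_t)-A_{t-1}f(x_{t-1})$. By convexity, $\Psi(z_t)\ge A_t\Psi(x_t)-A_{t-1}\Psi(x_{t-1})$. By definition, $H_t(z_t)=A_tr(x_t)-A_{t-1}r(x_{t-1})$. Therefore
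$$\inf_Z Q_t\ge\inf_Z Q_{t-1}+A_tG(x_t)-A_{t-1}G(x_{t-1}).$$
Since $Q_0\ge0$, summing gives
$$\inf_Z Q_{7N}\ge8N\,G(x^+)-N\,G(x).\tag{14}$$

**Upper bound on $Q_{7N}$.** Let $u\in X\cap\operatorname{dom}\Psi$. We have $\nabla H_t(z_t)=\nabla r(x_t)$, so (13) with $\phi=r$ gives
$$\bar H_t(u)\le r(x_t)+\langle\nabla r(x_t),u-x_t\rangle=r(u)-D_h(u,x_t).$$
The divergence $D_h(u,y)=h(u)+h^*(\nabla h(y))-\langle\nabla h(y),u\rangle$ is convex as a function of $\nabla h(y)$. Hence $\sum_tD_h(u,x_t)\ge7N\,D_h(u,a^+)$. The models in (12) lie below $f$ and have total weight $t$. Thus
$$Q_{7N}(u)\le(\Lambda+1)D_R(u,a)+7N\,G(u)-7N\mu D_h(u,a^+).\tag{15}$$

**Conclusion.** Combine (14), (15) and Lemma 7(ii), and divide by $8N$:
$$G(x^+)-G(u)+\tfrac78\mu D_h(u,a^+)\le\tfrac18\big(G(x)-G(u)\big)+C_1N^{-\gamma}D_h(u,a).$$
With $N=\lceil(10C_1/\mu)^{1/\gamma}\rceil$ we have $C_1N^{-\gamma}\le\frac7{64}\mu$, which gives (2). ∎

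*Implementation.* Step 1 minimizes $\Psi$ plus a separable convex function, as a Bregman proximal step does. Once $z_t$ is computed, $K_{t-1}$ in (12) may be replaced by its tangent at $z_t$. This preserves the minimizer and minimum of $P_t$, the convexity of $P_t-\Lambda R$, and (15). So the method needs only $O(n)$ memory.

## 4. Polynomial kernels and $s<1$

Here $X$ is closed and $h\in C^1(X)$. We use the scheme of [3, 11] with a moving, averaged divergence:
$$V_x(u,z)=\int_0^1D_h\big(x+\tau(u-x),\,x+\tau(z-x)\big)\frac{d\tau}\tau.$$
This is the Bregman divergence of the convex $C^1$ function $z\mapsto\int_0^1[h(x+\tau(z-x))-h(x)]\,d\tau/\tau$.

**Lemma 8.** *There is a constant $\Gamma$ such that the following hold for $x,z,u\in X$, $0<\theta\le\frac12$ and $x'=x+\theta(z-x)$.*

*(i) $V_x(u,x)\le D_h(u,x)$.*

*(ii) $V_{x'}(u,z)\le V_x(u,z)/(1-\theta)$.*

*(iii) $D_h\big(x+\theta(u-x),\,x'\big)\le\Gamma\theta^\gamma\,V_x(u,z)$.*

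*(iv) $D_h(u,x)\le CD_h(x,u)$.*

*Proof.* By convexity, $D_h(p+\tau v,p)/\tau$ is nondecreasing in $\tau$. This gives (i).

For (ii), put $v=u-z$ and $\sigma=\theta+(1-\theta)\tau\ge\tau$. Let $p_\sigma=x+\sigma(z-x)$, which equals $x'+\tau(z-x')$. Then
$$V_{x'}(u,z)=\int_0^1\frac{D_h(p_\sigma+\tau v,p_\sigma)}\tau\,d\tau\le\int_\theta^1\frac{D_h(p_\sigma+\sigma v,p_\sigma)}\sigma\,\frac{d\sigma}{1-\theta}\le\frac{V_x(u,z)}{1-\theta}.$$

For (iii), put $\zeta_\sigma=z+\sigma v$. Taylor's formula gives
$$D_h\big(x+\tau(u-x),x+\tau(z-x)\big)=\tau^2\int_0^1(1-\sigma)\,q_\sigma(\tau)\,d\sigma,$$
where $q_\sigma(\tau)=\nabla^2h(x+\tau(\zeta_\sigma-x))[v,v]$. It therefore suffices to show, for $0<\sigma<1$, that
$$q_\sigma(\theta)\le\Gamma\theta^{\gamma-2}\int_0^1\tau\,q_\sigma(\tau)\,d\tau.\tag{16}$$

If $h$ is a polynomial, $q_\sigma$ is a nonnegative univariate polynomial of bounded degree. Then (16) holds with $\gamma=2$, by equivalence of norms in finite dimension.

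For $h_s$, work in one coordinate with $v\ne0$, so that $\zeta_\sigma>0$. Put $M=\max(x,\zeta_\sigma)$ and $y_\tau=x+\tau(\zeta_\sigma-x)\le M$.

* If $0<s<1$, then $y_\theta\ge\theta M\ge\theta y_\tau$. So $\varphi''(y_\theta)\le\theta^{-s}\varphi''(y_\tau)$, and (16) holds with $\Gamma=2$.
* If $s\le0$, then $y_\tau\ge M/4$ for $\tau\in[\frac14,\frac34]$. So (16) holds with $\Gamma=4^{1-s}$.

For (iv), let $\phi(\tau)=D_h(x+\tau(u-x),x)$. Since $\gamma>1$, we can fix $\theta\le\frac12$ with $\Gamma\theta^{\gamma-1}\le\frac12$. By (iii) with $z=x$ and (i), $\phi(\theta)\le\frac\theta2\phi(1)$. By convexity of $\phi$,
$$D_h(x,u)=\phi'(1)-\phi(1)\ge\frac{\phi(1)-\phi(\theta)}{1-\theta}-\phi(1)\ge\frac\theta2D_h(u,x).\qquad∎$$

*Proof of Proposition 4 in the remaining cases.* Put $\tilde\Psi=\Psi+\mu r$, $A_t=N+t$ and $\beta=\Gamma(8N)^{2-\gamma}$. Start from $x_0=z_0=x$. For $t=1,\dots,7N$ set
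$$\begin{aligned}y_t&=(A_{t-1}x_{t-1}+z_{t-1})/A_t,\\ z_t&\in\arg\min_z\Big\{\operatorname{lin}_{y_t}(z)+\tilde\Psi(z)+\frac\beta{A_{t-1}}V_{x_{t-1}}(z,z_{t-1})\Big\},\\ x_t&=(A_{t-1}x_{t-1}+z_t)/A_t.\end{aligned}$$
Lemma 8(iii) with $\theta=1/A_t$ gives $A_tD_h(x_t,y_t)\le\frac\beta{A_{t-1}}V_{x_{t-1}}(z_t,z_{t-1})$. Using relative smoothness and convexity, and then (1) and Lemma 8(ii), we obtain
$$\begin{aligned}A_tG(x_t)-A_{t-1}G(x_{t-1})&\le\operatorname{lin}_{y_t}(z_t)+\tilde\Psi(z_t)+\frac\beta{A_{t-1}}V_{x_{t-1}}(z_t,z_{t-1})\\&\le G(u)+\frac\beta{A_{t-1}}V_{x_{t-1}}(u,z_{t-1})-\frac\beta{A_t}V_{x_t}(u,z_t).\end{aligned}$$
Sum over $t$ and use Lemma 8(i). With $x^+=a^+=x_{7N}$,
$$G(x^+)-G(u)\le\tfrac18\big(G(x)-G(u)\big)+\Gamma N^{-\gamma}D_h(u,x).$$

Take $u=u^*$, a minimizer of $G$. By Lemma 8(iv) and (1), $D_h(u^*,x)\le C(G(x)-G(u^*))/\mu$. So for a suitable $N=O(\mu^{-1/\gamma})$ we have $G(x^+)\le\frac14G(x)+\frac34G(u^*)$. This implies (2) for every $u$. ∎

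## 5. Lower bounds: proof of Theorem 3

### Construction

Put $m=T+1$, $B=12m$ and $n=mB^2+m$. Choose distinct *hidden* indices $i_1,\dots,i_m\in\{1,\dots,n\}$ uniformly at random. For $\xi\in\mathbb R$ and $r>0$ define
$$\psi(\xi,r)=\max_{0\le w\le1}\Big[\Big(w-\frac{w^2}2\Big)r-w\xi\Big]=\begin{cases}r/2-\xi,&\xi\le0,\\(r-\xi)^2/(2r),&0\le\xi\le r,\\0,&\xi\ge r.\end{cases}$$
This function is nonnegative, jointly convex, nonincreasing in $\xi$ and nondecreasing in $r$. Its derivative in $r$ is $\frac12(1-\xi_+^2/r^2)_+$.

Let $\chi(t)=\int_0^t\min(1,w_+)\,dw$. Put $r_{i_j}(\lambda)=\max\{1,\lambda-6(j-1)\}$ for the hidden indices, and $r_i\equiv1$ for all other indices. For $\xi\in\mathbb R^n$ and $\lambda\in[0,B]$ define
$$\Phi(\xi,\lambda)=-\frac\lambda4+\sum_{i=1}^n\Big[\psi(\xi_i,r_i(\lambda))+\frac1{2B}\,\chi\Big(\xi_i-2+\frac\lambda B\Big)\Big].$$
For a number $a\ge0$ chosen below, set
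$$\alpha=\frac12\inf_{0<t<B}\frac{\max(1,t)}{(a+t)^s},\qquad f(x)=\alpha\min_{0\le\lambda\le B}\Phi(x-a\mathbf 1,\lambda),\qquad x^0=(a+1)\mathbf 1.$$
We write $\xi=x-a\mathbf 1$ throughout.

### Step 1: $f$ is in the class

The function $\Phi$ is jointly convex, so $f$ is convex on $\mathbb R^n$. For fixed $\lambda$, $\Phi$ is separable, $C^1$ and piecewise quadratic in $\xi$. Its second derivative in $\xi_i$ vanishes outside $[0,B]$. On $(0,B)$ it is at most
$$\frac{\mathbf 1_{\xi_i<r_i}}{r_i}+\frac{\mathbf 1_{1<\xi_i<3}}{2B}\le\frac2{\max(1,\xi_i)}.$$
By the choice of $\alpha$, the function $h_s-\alpha\Phi(\cdot-a\mathbf 1,\lambda)$ is convex on $X$. So is its maximum over $\lambda$, which is $h_s-f$. In the same way $\alpha\|x\|_2^2-f$ is convex on $\mathbb R^n$, so $f$ is $C^1$.

### Step 2: the minimum

Consider the box in which $\xi_i\in[1,B]$ for hidden $i$ and $\xi_i=1$ for all other $i$. Projecting $\xi$ onto this box does not increase $\Phi(\xi,\lambda)$ for any $\lambda$. Indeed, raising a coordinate to 1 does not increase its $\psi$ term and leaves its $\chi$ term zero. Lowering a coordinate to its upper endpoint leaves its $\psi$ term zero and does not increase its $\chi$ term.

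Hence $f$ has a minimizer in the box. Every point $x$ of the box satisfies
$$D_{h_s}(x,x^0)\le D_0:=m\,D_\varphi(a+B,a+1).$$
Take $\lambda=B$ and set all hidden $\xi_i$ equal to $B$. This gives
$$\min f\le\alpha\big(-3m+\tfrac m2\big)=-\tfrac52\alpha m.\tag{17}$$

### Step 3: each query reveals at most one hidden index

Let $\Phi_j$ and $f_j$ be defined like $\Phi$ and $f$, but with only $i_1,\dots,i_j$ hidden. Call coordinate $i$ *heavy* at $x$ if $\xi_i>3$. Call $x$ *$j$-good* if it has at least $B^2/2$ heavy coordinates, or if $i_j$ is not heavy at $x$.

**Claim.** If $x$ is $j$-good, then $f=f_j$ near $x$, and $f(x)\ge-\frac32\alpha j$.

Every term of $\Phi$ and $\Phi_j$ other than $-\lambda/4$ is nonnegative and nondecreasing in $\lambda$.

Suppose $x$ has at least $B^2/2$ heavy coordinates. They remain heavy near $x$, and each contributes slope $1/(2B^2)$ in $\lambda$ through its $\chi$ term. So $\Phi$ and $\Phi_j$ are nondecreasing in $\lambda$ on $[0,B]$.

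Suppose instead that $i_j$ is not heavy. Then $\xi_{i_j}<4$ near $x$. For $\lambda\ge6j$ we have $r_{i_j}(\lambda)\ge6$, so the $\psi$ term of $i_j$ has slope at least $\frac12(1-\frac{16}{36})>\frac14$. So $\Phi$ and $\Phi_j$ are increasing in $\lambda$ on $[6j,B]$.

In either case both minima are attained in $[0,6j]$. On that interval $\Phi=\Phi_j\ge-6j/4$. This proves the claim.

Now fix the algorithm's random bits, and treat its output as query number $m$. Consider a simulated run in which query $j$ is answered using $f_j$. In that run, query $j$ depends only on $i_1,\dots,i_{j-1}$. Given these, $i_j$ is uniform on at least $n-m=mB^2$ indices. So query $j$ fails to be $j$-good with probability at most $(B^2/2)/(mB^2)=1/(2m)$.

With probability at least $1/2$, query $j$ is therefore $j$-good for every $j$. On this event the claim shows, by induction, that the true run coincides with the simulated run. It also gives $f(\hat x)\ge-\frac32\alpha m$. By (17),
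$$f(\hat x)-\min f\ge\alpha m=\frac\alpha{D_\varphi(a+B,a+1)}\,D_0.\tag{18}$$

### Step 4: the choice of $a$

Write $D_\varphi$ for $D_\varphi(a+B,a+1)$.

* **$s>1$.** Take $a=B^{1-1/s}$, so that $a^{-s}=B^{1-s}$. Considering $t\le a$ and $t>a$ separately gives $\alpha\ge2^{-s-1}a^{-s}$. Also $D_\varphi\le Ba^{1-s}/(s-1)$. So $\alpha/D_\varphi\ge c/(aB)=cB^{-(2-1/s)}$.
* **$0<s<1$.** Take $a=0$. Then $\alpha=\frac12$ and $D_\varphi\le B^{2-s}/(1-s)$.
* **$s=1$.** Take $a=0$. Then $\alpha=\frac12$ and $D_\varphi\le B\log B$.
* **$s\le0$.** Take $a=B$. Then $\alpha\ge\frac12B^{-s}$ and $D_\varphi\le\frac12B^2(2B)^{-s}$.

Since $B=12(T+1)$, (18) gives the first assertion of Theorem 3 in every case.

### Step 5: strongly convex instances

Let $s\neq1$, $\mu=\alpha m/(2D_0)$ and $\tilde f=f+\mu D_{h_s}(\cdot,x^0)$. By Step 4, its condition number is at most $1+1/\mu\le CT^{\gamma(s)}$.

The added term does not depend on the hidden indices, so Step 3 applies. It gives $\tilde f(\hat x)\ge-\frac32\alpha m$ with probability at least $1/2$. By Step 2, $\min\tilde f\le-2\alpha m$. Finally, $\tilde f(x^0)\le0$ and $\tilde f\ge-3\alpha m$ everywhere. The final error is thus at least $\alpha m/2$, while the initial error is at most $3\alpha m$. ∎

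## 6. Scope and remaining questions

Theorem 1 concerns guarantees that are uniform in the dimension and linear in $D_h(x^*,x^0)$, as is standard for relative smoothness. The hard log-barrier instances have $n\asymp T^3$ and $D_0\asymp T^{3/2}$. This is consistent with faster asymptotic rates on a fixed instance, such as those in [18].

For $s>1$, the proof uses relative smoothness on the whole orthant, not only on the feasible set. The logarithmic gap at $s=1$ and the optimal rate for the matrix barrier $-\log\det$ are not settled here.
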